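\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ord}{\operatorname{ord}}
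\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Ztop}{Z^{\mathrm{top}}}

\title[Pole orders and Bernstein--Sato multiplicities]
{Pole orders and Bernstein--Sato multiplicities for locally spherical ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E18, 14F10, 14M27}
\keywords{monodromy conjecture, Bernstein--Sato polynomial, spherical variety}

\begin{document}

\begin{abstract}
Let $\af$ be an ideal on a smooth complex variety. We call $\af$ locally
spherical if its normalized blow-up, together with the ideal and the volume
forms, is \'etale locally modelled on spherical varieties. For such ideals we
prove the strong monodromy conjecture with multiplicities: the order of a pole
of the topological zeta function is at most its multiplicity as a root of the
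Bernstein--Sato polynomial. The same bound is obtained for the motivic zeta
function of an ideal with invariant integral closure on a smooth spherical
variety.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about multiple poles of the zeta functions attached to a non-zero
ideal sheaf $\af$ on a smooth complex variety $X$ of dimension $n$.

Let $\varphi$ be a log resolution of $\af$ which is an isomorphism outside the
zero set $V(\af)$. Let $E_i$ be the components of $\varphi^{-1}V(\af)$, and let
$N_i$ and $a_i-1$ be the orders of $\af$ and of the Jacobian along $E_i$. Write
$E_I^\circ$ for the set of points that lie on $E_i$ exactly for $i\in I$. For
constructible $C\subset X$ the topological and motivic zeta functions of Denef
and Loeser \cite{DL1}, \cite{DL2} are
\begin{align}
\Ztop_{\af,C}(s)&=\sum_I\chi(E_I^\circ\cap\varphi^{-1}C)
 \prod_{i\in I}\frac1{a_i+N_is},\label{top}\\
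Z_{\af,C}(T)&=\LL^{-n}\sum_I[E_I^\circ\cap\varphi^{-1}C]
 \prod_{i\in I}\frac{(\LL-1)\LL^{-a_i}T^{N_i}}{1-\LL^{-a_i}T^{N_i}}.\label{mot}
\end{align}
The latter has coefficients in $\cM=K_0(\mathrm{Var}_\C)[\LL^{-1}]$. Let
$b_\af(s)$ be the Bernstein--Sato polynomial of $\af$, see \cite{BMS}. The
strong monodromy conjecture of Igusa, Denef and Loeser predicts that every pole
of $\Ztop_{\af,C}$ is a root of $b_\af$. In its sharpest form it predicts that
the order of the pole is at most the multiplicity of the root, that is,
\begin{equation}\label{conj}
b_\af(s)\,\Ztop_{\af,C}(s)\in\Q[s].
\end{equation}

The inclusion of poles among roots is known for plane curves \cite{Loe}, for
hyperplane arrangements \cite{DY}, and for the so-called remarkable poles
\cite{BSZ}. In the presence of a group it is known, $p$-adically, for reduced
irreducible regular prehomogeneous vector spaces \cite{KSZ} and for monomial
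ideals \cite{HMY}. It also holds for maximal minors and sub-maximal Pfaffians
\cite{LRWW} and for the symmetric determinant \cite{LZ}. Less is known about
multiple poles. Reduced plane curves are treated in \cite{Loe}, and poles of
order $n$ at isolated singularities in \cite{MTV}. Multiplicities of roots are
compared with Archimedean zeta functions and with the weight filtration in
\cite{LY}, where semi-invariants on spherical varieties are among the examples.

We prove \eqref{conj} under a local condition on the normalized blow-up
$\pi:Y\to X$ of $\af$. No group is required to act on $X$.

\begin{definition}\label{model}
A {\it model} is a normal spherical variety $W$ for a connected reductive group
$G$, with a $G$-stable invertible ideal $\cI$ and a $G$-stable invertible sheaf
$\cK$ of rational top forms, such that $W\setminus V(\cI)$ is smooth with
canonical sheaf $\cK$. The ideal $\af$ is {\it locally spherical} if
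$(Y,\af\cO_Y,\pi^*\Omega^n_X)$ is \'etale locally isomorphic to a model at each
point of $Y$.
\end{definition}

The main result is:

\begin{theorem}\label{main}
Let $\af$ be locally spherical. Then $b_\af(s)\Ztop_{\af,C}(s)$ is a polynomial
for every constructible $C\subset X$.
\end{theorem}

If $X$ is spherical and the integral closure of $\af$ is $G$-stable, then $Y$
is itself a model. This case contains all monomial ideals, all invariant ideals
on generic, symmetric or skew-symmetric matrices, and all their reductions.
Here we obtain a motivic statement. Given $\alpha\in\Q_{>0}$, let
$\cR_k\subset\cM((T))$ be the $\cM[T^{\pm1}]$-span of the finite products
$$\prod_j(1-\LL^{-a_j}T^{N_j})^{-1},\qquad a_j\in\Z,\ N_j\in\Z_{>0},$$
in which $a_j=\alpha N_j$ for at most $k$ indices $j$. Thus $\cR_k$ consists of
the series with a pole of order at most $k$ at $-\alpha$.

\begin{theorem}\label{main2}
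Let $X$ be a smooth spherical $G$-variety and let $\af$ have $G$-stable
integral closure. If $-\alpha$ has multiplicity $k\ge0$ as a root of $b_\af$,
then $Z_{\af,C}(T)\in\cR_k$ for every constructible $C\subset X$.
\end{theorem}

In Section \ref{S:res} we single out the {\it resonant} orbits $O$ of a model
and attach an integer $m(O)$ to each. In Section \ref{S:roots} we show that
$-\alpha$ is a root of multiplicity at least $m(O)$. The use of periods to
produce roots goes back to Malgrange \cite{Mal} and Loeser \cite{Loe}; in order
to see multiplicities we integrate over a non-compact chain in $Y$. In Section
\ref{S:poles} we show that the order of the pole is at most the largest $m(O)$.
A homogeneity argument, of the kind used by Igusa for prehomogeneous vector
spaces, bounds the order by the length of a chain of resonant orbits. The bound
by $m(O)$ then comes from a comparison with two auxiliary models. The proofs are
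completed in Section \ref{S:end}, which also contains further examples.

\section{Spherical models}

\subsection{Notation}
We fix a Borel subgroup $B\subset G$ and write $G'$ for the derived group. A
normal $G$-variety $W$ is spherical if $B$ has an open orbit. Then $B$ has only
finitely many orbits. The $B$-stable prime divisors which meet the open
$G$-orbit are the {\it colors}. A model is {\it framed} if $G$-semi-invariant
global generators $f$ of $\cI$ and $\omega$ of $\cK$ are given.

\subsection{The local structure theorem}\label{lst}
For a $G$-orbit $O\subset W$ set $W_O=\{x\in W\mid \overline{Bx}\supset O\}$.
We use the following form of the theorem of Brion, Luna and Vust, see
\cite{BLV}, \cite[\S2]{Kn1} and \cite[\S15]{Tim}.
\begin{itemize}
\item $W_O$ is open and affine, and its complement is the union of the
$B$-stable prime divisors not containing $O$. Its stabilizer is a parabolic
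subgroup $P\supset B$.
\item There are a Levi decomposition $P=LU$ and a closed $L$-stable
$S\subset W_O$ such that $U\times S\to W_O$ is an isomorphism.
\item $S$ is a normal affine spherical $L$-variety. Its unique closed orbit is
$O_S:=O\cap S$, and $L'$ fixes $O_S$ pointwise.
\end{itemize}
We call $S$ the {\it slice} at $O$, and we let $du$ be an invariant volume form
on the affine space $U$.

\begin{lemma}\label{frame}
Let $W$ be a model. On $W_O$ the sheaves $\cI$ and $\cK$ have generators $f$
and $du\wedge\omega$, where $f$ and $\omega$ are $L$-semi-invariants on $S$. In
particular $S$ is a framed model.
\end{lemma}

\begin{proof}
A $P$-linearized line bundle on $U\times S$ is the pull-back of an
$L$-linearized line bundle on $S$. The isotropy character at a point of $O_S$
factors through a subgroup of the torus $L/L'$, so it extends to $L$. Hence
there is a nowhere vanishing semi-invariant section over $O_S$. By complete
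reducibility it lifts to a semi-invariant section over $S$. The zero set of the
lift is closed and $L$-stable and misses $O_S$, so it is empty.
\end{proof}

A torus which acts on $W$ and commutes with $G$ preserves every $B$-orbit and
every line of $B$-eigenfunctions or $B$-eigenforms of top degree. We may
include such a torus in $G$. This does not change the orbits or the isomorphism
classes of the slices, and it makes the slices stable under the torus.

\subsection{Gradings}\label{gradings}
Let $S$ be any normal affine spherical $L$-variety, and let
$\C[S]=\bigoplus_{\lambda\in\Lambda^+}V_\lambda$ be the decomposition by highest
weights. Let $\Lambda$ be the lattice generated by $\Lambda^+$, let $\Lambda^c$
consist of the characters of $L$ in $\Lambda$, and let
$\Lambda^0=\Lambda^+\cap-\Lambda^+\subset\Lambda^c$.

The set $\cV$ of $L$-invariant $\Q$-valued valuations of $\C(S)$ embeds in the
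dual of $\Lambda_\Q$, and $v(\sum g_\lambda)=\min\{v(\lambda)\mid
g_\lambda\ne0\}$. It is the cone defined by $v(\lambda+\mu-\nu)\le0$ for
$V_\nu\subset V_\lambda V_\mu$, and every orbit closure is the center of some
$v\in\cV$, see \cite[\S\S1, 5]{Kn1}. Fix a Weyl group invariant rational scalar
product on the weights. By Brion's theorem \cite{Br1},
$$\cV=\{v\mid v(\sigma)\le0\text{ for all }\sigma\in\Sigma\},$$
where the spherical roots $\sigma\in\Sigma$ are linearly independent
non-negative combinations of simple roots with $(\sigma,\sigma')\le0$ for
$\sigma\ne\sigma'$. Set
$$\cE(S)=\{e\in\Lambda_\Q^*\mid e(\Sigma)=0,\ e(\Lambda^0)=0\}.$$
Each $e\in\cE(S)$ defines a grading of the algebra $\C[S]$, with $V_\lambda$ in
degree $e(\lambda)$. For integral $e$ this is an action of $\C^\times$ which
commutes with $L$. We call $e$ {\it contracting} if $e>0$ on
$\Lambda^+\setminus\Lambda^0$. The existence of such gradings is known, cf.\
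\cite{Kn2}; we need the following precise form.

\begin{lemma}\label{proj}
\begin{enumerate}
\item If $v\in\cV$ is non-negative on $\Lambda^+$, there is $e\in\cE(S)$ with
$e\ge v$ on $\Lambda^+$ and $e=v$ on $\Lambda^c$.
\item If $S$ is a slice, the contracting elements form a non-empty open cone in
$\cE(S)$. They all define the same equivariant retraction $p:S\to O_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\Lambda_\Q$ with its dual and let $e=v+\sum c_\sigma\sigma$ be the
orthogonal projection of $v$ to $\Sigma^\perp$. The inverse of the Gram matrix
of the obtuse system $\Sigma$ has non-negative entries, so $c_\sigma\ge0$. Now
$(\sigma,\lambda)\ge0$ for dominant $\lambda$, with equality for characters.
This gives (1).

Let $S$ be a slice. If $V_\lambda$ does not vanish on the $L'$-fixed orbit
$O_S$, it is spanned by a semi-invariant without zeros. Thus
$\C[O_S]=\bigoplus_{\lambda\in\Lambda^0}V_\lambda$. Apply (1) to a valuation
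with center $O_S$.
\end{proof}

\section{Resonant orbits}\label{S:res}

From now on $\alpha\in\Q_{>0}$ is fixed. Let $S$ be the slice of a model at an
orbit $O$, with frame $(f,\omega)$, and let $\chi_f$ be the weight of $f$. For
$e\in\cE(S)$ both $f$ and $\omega$ are homogeneous. Their degrees
$N(e)=e(\chi_f)$ and $a(e)$ are linear in $e$. They do not depend on the frame,
because units have degree zero.

\begin{definition}
The orbit $O$, and also its slice, is {\it resonant} if $O\subset V(\cI)$ and
$a=\alpha N$ on $\cE(S)$. In this case we set
$$m(O)=\rank\Lambda^c-\rank\Lambda^0.$$
\end{definition}

\begin{lemma}\label{open}
If $S$ is resonant, then $S^\circ:=\{f\ne0\}$ is a single $L$-orbit.
\end{lemma}

\begin{proof}
The variety $S^\circ$ is smooth, affine and spherical. Suppose it has a
non-open orbit. Lemma \ref{proj}(1), applied to a valuation centered there,
gives a non-trivial non-negative grading $e\in\cE(S^\circ)\subset\cE(S)$. Since
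$f$ is a unit on $S^\circ$ we have $N(e)=0$. On the other hand $e$ has a fixed
point in $S^\circ$, and $a(e)$ is the sum of the cotangent weights there. These
are non-negative and not all zero, a contradiction.
\end{proof}

\subsection{A chain in a resonant slice}\label{chain}
Let $S$ be resonant and $m=m(O)$. Fix $o\in O_S$, put $S_0=p^{-1}(o)$, and pick
$z\in S_0\cap S^\circ$. For $\chi\in\Lambda^c$ let $h_\chi$ be the
semi-invariant of weight $\chi$ with $h_\chi(z)=1$. We may assume $f(z)=1$.
Dividing $\omega$ by an invariant volume form of $O_S$ gives a volume form
$\omega_0$ on $S_0\cap S^\circ$. Set $\Omega_0=f^{-\alpha}\omega_0$. This
multivalued form is $L'$-invariant, and by resonance it has degree zero for
every $e\in\cE(S)$.

Let $\cC\subset(\Lambda^c_\R)^*$ be the cone dual to $\Lambda^c\cap\Lambda^+$,
and $\partial\cC$ its relative boundary. It has dimension $m$. By Lemma
\ref{open} the $h_\chi$ are units on $S^\circ$. As $S$ is normal, $\cC$ is
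spanned by the restrictions of the valuations of the components of $\{f=0\}$.
In particular $\chi_f>0$ on $\cC\setminus\{0\}$.

\begin{lemma}\label{Phi}
There are a compact manifold $\gamma$ with a volume form $dk$ and a continuous,
piecewise smooth map $\Phi:\cC\times\gamma\to S_0\cap S^\circ$ such that:
\begin{enumerate}
\item $h_\chi(\Phi(q,k))=\exp(-q(\chi))$ for all $\chi\in\Lambda^c$.
\item $\Phi^*\Omega_0$ is a non-zero constant multiple of $dq\wedge dk$.
\item For $g\in\C[S]$ the function $g\circ\Phi$ and its first derivatives are
bounded, and $\Phi(q,k)\to o$ uniformly as $\dist(q,\partial\cC)\to\infty$.
\end{enumerate}
Moreover, $\Omega_0\ne d(f^{-\alpha}\eta)$ for every regular form $\eta$ on
$S_0\cap S^\circ$.
\end{lemma}

\begin{proof}
The $h_\chi$ map the homogeneous space $S^\circ$ onto the torus $S^\circ/L'$.
Thus $L'z$ is closed in $S^\circ$, hence affine, and its stabilizer is
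reductive by Matsushima's theorem. Choose a maximal compact subgroup
$K\subset L'$ containing a maximal compact subgroup of this stabilizer, and let
$\gamma=Kz$. Then $T_z\gamma$ is a real form of $T_z(L'z)$.

Let $e$ be contracting. Its restriction to $\Lambda^c$ lies in the interior of
$\cC$. Triangulate $\partial\cC$ without new rays and join it to this interior
ray. Lift the interior ray to $e$. By Lemma \ref{proj}(1) each other ray has a
lift in $\cE(S)$ which is non-negative on $\Lambda^+$. Linear extension over
the simplicial cones gives a section $\phi:\cC\to\cE(S)_\R$. Let $\Phi(q,k)$ be
the image of $k$ under the automorphism that multiplies $V_\lambda$ by
$\exp(-\phi(q)(\lambda))$. Then (1) holds. So does (3), since the coefficient
of $e$ in $\phi(q)$ tends to infinity with $\dist(q,\partial\cC)$.

On each simplicial cone $\Phi^*\Omega_0$ is invariant under translations and
under $K$. The quotient $T_zS_0/T_z(L'z)$ is the complex span of $\cC$, and the
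vector defined by $\phi(q)$ has class $q$ in it. Hence the value of
$\Phi^*\Omega_0$ at $(0,z)$ is non-zero and is the same for all cones. In
particular $\gamma$ has a $K$-invariant volume form $dk$, and (2) holds.

Finally, the lifted rays of one simplicial cone generate an $m$-dimensional
torus acting on $S_0$. Let $A$ be a finite cover of its compact form on which
$\alpha\chi_f$ is a character. The same computation shows that $\Omega_0$ has
non-zero integral over the cycle $A\times\gamma$. The last assertion follows
from Stokes' theorem.
\end{proof}

\subsection{Slices of slices}
An orbit of $W$ can break up into several orbits of a slice. The next lemma
shows that this creates no new resonance.

\begin{lemma}\label{inherit}
Let $W$ be a model, $W_O=U\times S$, and let $O_1$ be a resonant $L$-orbit in
$S$. Then $U\times O_1$ is open in a resonant $G$-orbit $O_2$, and
$m(O_2)=m(O_1)$.
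\end{lemma}

\begin{proof}
Write $S_{O_1}=U_1\times S_1$, with stabilizer $P_1\subset L$, and let
$W_1=U\times U_1\times S_1$. Let $\Theta\subset W_1$ be the product of
$U\times U_1$ with the closed orbit of $S_1$. It is the open $B$-orbit in
$U\times O_1$. Grade $\C[W_1]$ by a contracting element of $\cE(S_1)$. The
ideal of $\Theta$ is the part of positive degree.

Let $(f,\omega)$ be the frame of $S$. By resonance the form
$\Omega=f^{-\alpha}du\wedge\omega$ on $W_1$ has degree zero. Let $\zeta$ be a
vector field from the Lie algebra of $G$. Since $\cI$ and $\cK$ are $G$-stable,
the Lie derivative of $\Omega$ along $\zeta$ is $c\,\Omega$ with
$c\in\C[W_1]$. There are no functions of negative degree. Hence the component
$\zeta_{-j}$ of degree $-j<0$ preserves $\Omega$ and is tangent to the fibers
of $W_1\to\Theta$. If $g$ has degree $j$, then $\zeta_{-j}g$ is constant on each
fiber, and on that fiber
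$$(\zeta_{-j}g)\,\Omega_0=d(g\,\iota_{\zeta_{-j}}\Omega_0).$$
Lemma \ref{Phi} for $S_1$ gives $\zeta_{-j}g=0$. Therefore $\zeta$ preserves
the ideal of $\Theta$, and $\Theta$ is open in a $G$-orbit $O_2$.

The set $W_1$ is open and $B$-stable, and each of its $B$-orbits has $\Theta$
in its closure. Thus $W_1=W_{O_2}$. Since $O\subset\overline{O_2}$, a divisor
not containing $O$ does not contain $O_2$. So the stabilizer of $W_{O_2}$ lies
in $P$, and it equals $P_1U$. Hence $S_1$ is also the slice at $O_2$.
\end{proof}

\section{Multiplicities of roots}\label{S:roots}

In this section $\af$ is an arbitrary non-zero ideal.

\subsection{The functional equation on the blow-up}
Let $y\in Y$. Shrink $X$ around $\pi(y)$ so that it has coordinates $x$ and
$\af=(f_1,\dots,f_r)$, with $f_1$ generating $\af\cO_{Y,y}$. The map
$$\nu=(\pi,f_2/f_1,\dots,f_r/f_1)$$
from a neighborhood of $y$ to $X\times\C^{r-1}$ has finite fibers.

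\begin{lemma}\label{BS}
There is an integer $D$ such that for every holomorphic function $u$ on an open
subset of $X\times\C^{r-1}$, and every local branch of $f_1^s$,
\begin{equation}\label{BSeq}
b_\af(s)\,u(\nu)f_1^s\,dx=\sum_{l=1}^Du_l(\nu)f_1^{s+l}\,dx+d(f_1^{s-D}\eta).
\end{equation}
Here the $u_l(\nu)$ and the coefficients of the $(n-1)$-form $\eta$ are values
at $\nu$ of fixed differential operators applied to $u$. These operators have
order at most $D$, are holomorphic on $X\times\C^{r-1}$, and are polynomial in
$s$.
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_r$ be coordinates on $\C^r$ and let $\delta$ be the delta
function of the graph of $(f_1,\dots,f_r)$. By definition \cite[\S2]{BMS},
$$b_\af\big(-\textstyle\sum_i\partial_{t_i}t_i\big)\,\delta=Q\delta,$$
where $Q$ is a sum of operators $R(x,\partial_x)t^\beta\partial_t^{\beta'}$ with
$|\beta|>|\beta'|$. For $\psi(x,t)$ holomorphic near a piece of the graph put
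$$\langle g\,\partial_t^\beta\delta,\psi\rangle
=g\cdot((-\partial_t)^\beta\psi)(x,f_1(x),\dots,f_r(x)).$$
For this pairing $t_i$ is symmetric, $\partial_{t_i}$ is skew-symmetric, and
$\partial_{x_j}$ satisfies the Leibniz rule. With $Q^*$ the formal adjoint,
integration by parts gives
$$\big\langle\delta,b_\af(\textstyle\sum t_i\partial_{t_i})\psi\big\rangle dx
=\langle\delta,Q^*\psi\rangle dx+d\eta_\psi,$$
where $\eta_\psi$ is linear in the derivatives of $\psi$ along the graph. Take
$\psi=t_1^su(x,t_2/t_1,\dots,t_r/t_1)$. It is homogeneous of degree $s$ in $t$,
and each term of $Q^*$ raises the degree by at least one.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{roots}
Suppose that $Y$ is, at some point, \'etale locally isomorphic to a model $W$
at a point $w_0$. Let $O$ be a resonant orbit with $w_0\in\overline O$. Then
$(s+\alpha)^{m(O)}$ divides $b_\af(s)$.
\end{theorem}

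\begin{proof}
The image in $W$ of a common \'etale neighborhood meets $U\times O_S$. We may
thus identify an analytic neighborhood of a general point of $U\times O_S$ with
a neighborhood of a point $y\in Y$. Since $\nu$ has finite fibers, we may assume
that its restriction to $U\times O_S$ is an immersion at $y$.

The center of $L$ is transitive on $O_S$. So near $y=(0,o)$ we can write
$Y=\Delta\times S_0$, where $\Delta$ is a polydisc with coordinates
$w_1,\dots,w_d$, and
$$f_1=\epsilon_1f,\qquad dx=\epsilon_2\,dw\wedge\omega_0 .$$
Here $f$ and $\omega_0$ are pulled back from $S_0$, and $\epsilon_1,\epsilon_2$
are units. By the immersion property there are holomorphic functions
$y_1,\dots,y_d$ near $\nu(y)$ with $y_i(\nu(w,o))=w_i$.

Let $\chi_1,\chi_2,\dots\notin\Lambda^0$ be finitely many generators of
$\Lambda^c\cap\Lambda^+$ modulo $\Lambda^0$, and let $h=\sum h_{\chi_j}$, pulled
back from $S_0$. The germ of $\nu$ is finite, so $h$ is a root of a monic
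polynomial $H$ whose coefficients are holomorphic near $\nu(y)$. Fix a
neighborhood of $y$ on which these data and $\log\epsilon_1$ are defined, and a
small torus $\TT=\{|w_1|=\dots=|w_d|=\mathrm{const}\}$ in $\Delta$. For $0<c<1$
put
$$\cC_c=\Big\{q\in\cC\ \Big|\ \sum_j\exp(-q(\chi_j))\le c\Big\}.$$
This set contains all points of $\cC$ far enough from $\partial\cC$, and its own
distance from $\partial\cC$ is positive and tends to infinity as $c\to0$. Let
$\Gamma$ be the $n$-chain
$$\TT\times\cC_c\times\gamma\to Y,\qquad(w,q,k)\mapsto(w,\Phi(q,k)).$$
It lies in $\{f_1\ne0\}$, where $\pi$ is an isomorphism, and $f>0$ on it. By
Lemma \ref{Phi}(3) we can choose $c$ so small that $\Gamma$ lies in a compact
neighborhood of $\TT\times\{o\}$ on which no $y_i\circ\nu$ vanishes. Avoiding
finitely many values of $c$, we also arrange that the function $\theta=H(c)$ is
non-zero at $\nu(y)$. Note that $\theta\circ\nu$ vanishes wherever $h=c$.

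We integrate \eqref{BSeq} over $\Gamma$ with
$$u=\frac{\theta^{D+1}}{y_1\cdots y_d}.$$
The form $\eta$ vanishes on the boundary $h=c$. At infinity
$f=\exp(-q(\chi_f))$ decays exponentially while $\eta$ stays bounded. So for
$\operatorname{Re}s>D$ Stokes' theorem gives $b_\af(s)I(s)=J(s)$, where
$$I(s)=\int_\Gamma u(\nu)f_1^s\,dx,\qquad
J(s)=\sum_{l\ge1}\int_\Gamma u_l(\nu)f_1^{s+l}\,dx.$$
By Lemma \ref{Phi}(1)--(2), $I$ is holomorphic for $\operatorname{Re}s>-\alpha$
and $J$ is holomorphic for $\operatorname{Re}s>-\alpha-1$. Up to a non-zero
constant,
\begin{align*}
I(s)&=\int_{\cC_c}\exp(-(s+\alpha)q(\chi_f))\,F(q,s)\,dq,\\
F(q,s)&=\int_{\TT\times\gamma}u(\nu)\,\epsilon_1^s\epsilon_2\,dw\,dk .
\end{align*}
The function $F$ is bounded, locally uniformly in $s$. As
$\dist(q,\partial\cC)\to\infty$ it tends, by Cauchy's formula, to
$$F_\infty(s)=(2\pi i)^d\vol(\gamma)\,\theta(\nu(y))^{D+1}
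\epsilon_1(y)^s\epsilon_2(y)\ne0.$$
Rescaling $q$ and using dominated convergence we obtain, with $m=m(O)$ and up
to the same constant,
$$\lim_{\varepsilon\downarrow0}\varepsilon^mI(-\alpha+\varepsilon)
=F_\infty(-\alpha)\int_\cC\exp(-q(\chi_f))\,dq\ne0.$$
Since $b_\af I=J$ remains bounded, $b_\af$ vanishes to order at least $m$ at
$-\alpha$.
\end{proof}

\section{Orders of poles}\label{S:poles}

\subsection{Twisted arcs}
We use the motivic volume of Loeser and Sebag \cite[\S4]{LS}. It assigns an
element of $\cM$ to a smooth separated quasi-compact rigid variety over
$\C((t))$ with a volume form, and it is computed on any weak N\'eron model. It
satisfies inclusion--exclusion, is unchanged on passing to a quasi-compact open
subset with the same $\C((t))$-points, and is multiplied by $\LL^{-a}$ when the
form is multiplied by $t^a$. It therefore extends additively to Boolean
combinations of such sets of points.

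Let $W$ be a framed model and $\A$ an affine space with its standard volume
form. Let $\xi$ be a rational cocharacter of a torus which acts on $W$ and
commutes with $G$. For a $\xi$-stable constructible $C\subset\A\times W$ let
$\cA^\xi(C)$ be the set of $\C((t))$-points $x$ of $\A\times\{f\ne0\}$ such that
$\lim_{t\to0}t^{-\xi}x$ exists and lies in $C$. The limit is taken after
adjoining a root of $t$. Set
$$Z^\xi(C)=\sum_j\vol\{x\in\cA^\xi(C)\mid\ord f(x)=j\}\,T^j\in\cM((T)).$$
If $C$ is open and affine, $\cA^\xi(C)$ is given by $\ord g\ge\deg_\xi g$ for
finitely many homogeneous generators $g$. The level sets of $\ord f$ are then
the points of affinoids, and they are empty for $j\ll0$. By Sumihiro's theorem
every $C$ is a Boolean combination of such open sets. So $Z^\xi(C)$ is defined
and additive in $C$.

By the valuative criterion, $Z^\xi(C)$ is unchanged when $C$ is pulled back
along a proper equivariant morphism which is an isomorphism over $\{f\ne0\}$.
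For $\xi=0$ we integrate over ordinary arcs, and $Z^0(C)$ is given by formula
\eqref{mot} on any log resolution, see \cite{DL2}.

\begin{lemma}\label{cone}
Let $S$ be a slice with $f|_{O_S}=0$, and let $e$ be integral and contracting.
For $\xi$-stable $C\subset\A\times O_S$ put $C^*=p^{-1}(C)\setminus C$. There is
an integer $d>0$ such that
$$Z^\xi(C)=\frac1{1-\LL^{-a(e)}T^{N(e)}}\sum_{i=1}^dZ^{\xi+\frac ide}(C^*).$$
\end{lemma}

\begin{proof}
Choose generators $g$ of $\C[S]$ which are homogeneous for $\xi$ and for $e$.
For $x\in\cA^\xi(C)$ let
$$c=\min_{\deg_eg>0}\frac{\ord g(x)-\deg_\xi g}{\deg_eg}.$$
This is positive, it is finite because $f(x)\ne0$, and it lies in $\frac1d\Z$
for a fixed $d$. It is the unique $c$ for which $t^{-\xi-ce}x$ has a limit
outside $\A\times O_S$. As $p$ is $e$-invariant, $\cA^\xi(C)$ is the disjoint
union of the sets $\cA^{\xi+ce}(C^*)$ for $c\in\frac1d\Z_{>0}$. Finitely many of
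them meet a given level set of $\ord f$. The automorphism $t^e$ replaces $c$ by
$c+1$ and multiplies $f$ and $\omega$ by $t^{N(e)}$ and $t^{a(e)}$. It remains
to sum a geometric series.
\end{proof}

\subsection{A first bound}
We order orbits by inclusion of their closures.

\begin{prop}\label{first}
Let $O$ be an orbit in a framed model and $C\subset\A\times O$. If every chain
of resonant orbits $\ge O$ has at most $k$ members, then $Z^\xi(C)\in\cR_k$.
\end{prop}

\begin{proof}
We use induction on the codimension of $O$, for all models, $\A$, $\xi$ and $k$
at once. Finitely many translates of $W_O$ cover $O$, and
$Z^\xi(gC)=Z^\xi(C)$ for $g\in G$. Hence $Z^\xi(C)$ is a finite sum of series
$Z^\xi(C')$ for the slice $S$, with $C'\subset(\A\times U)\times O_S$. The
codimension is unchanged, and the hypothesis passes to $S$ by Lemma
\ref{inherit}. So we may assume $W=S$ and $O=O_S$.

If $f$ does not vanish on $O$, it is a unit. Then $\ord f$ is constant on
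$\cA^\xi(C)$ and $Z^\xi(C)$ is a monomial. Otherwise we apply Lemma \ref{cone}
and split $C^*$ according to the orbits, which have smaller codimension. If $O$
is resonant, the resulting series lie in $\cR_{k-1}$. If not, they lie in
$\cR_k$, and by Lemma \ref{proj}(2) we can choose $e$ with
$a(e)\ne\alpha N(e)$.
\end{proof}

\begin{rmk}
This bound cannot be compared directly with Theorem \ref{roots}, because
$\cE(S)$ may contain gradings which no semi-invariant detects. For
$f=\sum_{i=1}^d x_iy_i$ on $\C^{2d}$, $d\ge2$, with
$L=\mathrm{GL}_d\times\C^\times$, the origin is resonant for $\alpha=d$. It has
$m=1$, while $\dim\cE=2$.
\end{rmk}

\subsection{Two auxiliary models}

\begin{prop}\label{aux}
Let $S$ be a resonant slice and $m=m(O_S)$. There are models $\tilde S$ and
$S^+$ for $L$, framed by the same $f$ and $\omega$ and with
$\{f\ne0\}=S^\circ$, and an equivariant factorization
$$S\hookrightarrow\tilde S\to S^+\to O_S$$
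of $p$, in which the first map is an open embedding and the second is proper,
such that:
\begin{enumerate}
\item Every chain of resonant orbits in $S^+$ has at most $m$ members.
\item The orbits in $\tilde S\setminus S$ are not resonant, and their dimension
exceeds $\dim O_S$.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Construction.} Let $q_i$ be rational generators of the rays of $\cC$.
Extend them linearly to all weights of $L$ so that they vanish on the roots.
Let $\rho^\vee$ be the half sum of the positive coroots and set
$$v_i=q_i-M\rho^\vee\in\cV,\qquad M\gg0.$$
After scaling, the $v_i$ are integral on $\Lambda$. Note that $v_i(f)>0$.

The weight monoid of $S^\circ$ is generated by $\Lambda^c$ and finitely many
$\lambda_j\in\Lambda^+\setminus\Lambda^c$. We take $M$ so large that all
$v_i(\lambda_j)\le0$. Suppose $\lambda=\chi+\sum n_j\lambda_j$, with
$\chi\in\Lambda^c$ and $n_j\ge0$, satisfies $v_i(\lambda)\ge0$ for all $i$.
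Then $q_i(\chi)\ge0$ for all $i$, and so $\chi$ and $\lambda$ lie in
$\Lambda^+$. Hence
$$R_0:=\{g\in\C[S^\circ]\mid v_i(g)\ge0\text{ for all }i\}$$
satisfies $\C[S]^{L'}\subset R_0\subset\C[S]$ and $R_0[1/f]=\C[S^\circ]$. It is
the part of degree zero in
$$R=\bigoplus_{k\ge0}\{g\in\C[S]\mid v_i(g)\ge-k\text{ for all }i\}\,\tau^k
\subset\C[S][\tau].$$
Put $v_i(\tau)=1$. The algebra $R$ is normal, being an intersection of
$\C[S][\tau]$ with valuation rings. It is finitely generated, since its monoid
of highest weights is so by Gordan's lemma. Set $S^+=\Spec R_0$ and
$\tilde S=\Proj R$. Then $\{\tau\ne0\}=S$ and $R[1/f]=\C[S^\circ][\tau]$. This
gives the models and the maps.

If $g\in R_0$ has $v_i(g)>0$ for all $i$, a power of $g$ is divisible by $f$. A
homogeneous element of $R$ of positive degree with the same property is
divisible by $\tau$. Therefore every orbit in $S^+\setminus S^\circ$ or in
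$\tilde S\setminus S$ lies in the center of some $v_i$.

{\it Resonant orbits in these centers are fixed by $L'$.} We use an
anticanonical section as in \cite{Br2}. The top exterior products of vector
fields from the Borel subalgebra of $L$ span a non-zero finite dimensional
module for the Borel subgroup. Evaluate $\omega$ on an eigenvector in this
module. The result is a highest weight vector $g_0\in\C[S^\circ]$, of weight
$\mu$ say. It vanishes on every color, since the vector fields are tangent to
the colors.

Let $O_1$ be a resonant orbit of $S^+$ or $\tilde S$ in the center of $v_i$.
Let $P_1=L_1U_1$ and $S_1$ be its parabolic subgroup and its slice, with
invariants $\Sigma_1$ and $\Lambda^0_1$ as in Section \ref{gradings}. The
lattice $\Lambda$ is the same for $S_1$ as for $S$, and
$\Lambda^0\subset\Lambda^0_1$. An element $e\in\cE(S_1)$ acts on
$U_1\times S_1$ and commutes with $P_1$. Hence it fixes the vector fields used
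above, and $a(e)=e(\mu)$. Thus resonance of $O_1$ means
$$\mu-\alpha\chi_f\in\Q\Sigma_1+\Q\Lambda^0_1 .$$
In the same way resonance of $S$ gives $\chi_0\in\Q\Lambda^0$ such that
$\kappa:=\mu-\alpha\chi_f-\chi_0$ lies in $\Q\Sigma$. Write
$\kappa=\kappa_1+\chi_1$ with $\kappa_1\in\Q\Sigma_1$ and
$\chi_1\in\Q\Lambda_1^0$. Since $\kappa$ is dominant and $\chi_1$ is a rational
character of $L_1$, the element $\kappa_1$ is dominant for $L_1$. So it is a
non-negative combination of the simple roots of $L_1$.

Suppose that $P_1\ne L$, and let $\beta$ be any simple root outside $L_1$. Then
$\langle\mu,\beta^\vee\rangle>0$. Otherwise the minimal parabolic subgroup of
$\beta$ would stabilize $\C g_0$, hence every color, and would lie in $P_1$. It
follows that
$$\langle\chi_1,\beta^\vee\rangle
=\langle\mu,\beta^\vee\rangle-\langle\kappa_1,\beta^\vee\rangle>0.$$
Thus $\chi_1$ is a non-zero dominant element of the span of the roots of $L$,
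and $v_i(\chi_1)<0$. But $v_i$ is non-negative on the local ring of $O_1$, so it
vanishes on $\Lambda_1^0$. This contradiction shows that $P_1=L$. By the local
structure theorem $L'$ fixes $O_1$.

{\it Conclusion.} The $L'$-fixed locus of $S^+$ embeds in $\Spec R_0^{L'}$,
which has dimension $\rank\Lambda^c=\dim O_S+m$. A resonant orbit of $S^+$ lies
in this locus, lies in $\{f=0\}$, and maps onto $O_S$. Its dimension can
therefore take only $m$ values, which proves (1).

At an $L'$-fixed point of $\tilde S$ some $L'$-invariant $g\tau^k$ with $k>0$
does not vanish. Here $g\in\C[S]^{L'}\subset R_0$, so $\tau$ does not vanish
and the point lies in $S$. Hence an orbit in $\tilde S\setminus S$ is not
resonant, and its fibers over $O_S$ have positive dimension. This proves (2).
\end{proof}

\subsection{The upper bound}

\begin{theorem}\label{poles}
Let $O$ be an orbit in a framed model and $C\subset\A\times O$. If $m(O')\le k$
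for every resonant orbit $O'\ge O$, then $Z^\xi(C)\in\cR_k$.
\end{theorem}

\begin{proof}
We repeat the induction of Proposition \ref{first}. By Lemma \ref{inherit} we
may again assume $W=S$ and $O=O_S$, and only the resonant case needs a new
argument. Let $\tilde C$ and $C^+$ be the preimages of $C$ in
$\A\times\tilde S$ and $\A\times S^+$. The cocharacter $\xi$ acts on both
models, as it acts by scalars on the $V_\lambda$. Since $\tilde S\to S^+$ is
proper,
$$Z^\xi(C)=Z^\xi(C^+)-Z^\xi(\tilde C\setminus C).$$
The first term lies in $\cR_{m(O)}\subset\cR_k$ by Propositions \ref{aux}(1)
and \ref{first}. By Proposition \ref{aux}(2) all resonant orbits of $\tilde S$
are orbits of $S$, and $\tilde C\setminus C$ lies over orbits of smaller
codimension than $O$. So the second term lies in $\cR_k$ by induction.
\end{proof}

\section{Proofs of the main theorems}\label{S:end}

Let $k$ be the multiplicity of $-\alpha$ as a root of $b_\af$.

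\begin{proof}[Proof of Theorem \ref{main2}]
The triple $(Y,\af\cO_Y,\pi^*\Omega^n_X)$ depends only on the integral closure
of $\af$, so it is a model. By Theorem \ref{roots} its resonant orbits have
$m(O)\le k$. By Lemma \ref{inherit} the same holds in every slice. Partition
$\pi^{-1}(C)$ into translates of constructible subsets of the sets
$U\times O_S$. This writes $Z_{\af,C}$ as a finite sum of series to which
Theorem \ref{poles} applies with $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The resolution $\varphi$ factors through $Y$. For $y\in Y$ define $\Ztop_y$ and
$Z_y$ by \eqref{top} and \eqref{mot}, with the fiber over $y$ in place of
$\varphi^{-1}C$. The series $Z_y$ is an integral over arcs with origin $y$. So
it is independent of the resolution and is unchanged in an \'etale
neighborhood. It can therefore be computed in the slice of a model, and
Theorem \ref{roots}, Lemma \ref{inherit} and Theorem \ref{poles} give
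$Z_y\in\cR_k$.

Send the class of a variety to its Hodge--Deligne polynomial evaluated at
$(\exp\frac x2,\exp\frac x2)$, and send $T$ to $\exp(-xs)$. Then
$$(1-\LL^{-a}T^N)^{-1}\longmapsto\frac1{1-\exp(-x(a+Ns))}
\in\frac1{x(a+Ns)}\,\Q[s][[x]].$$
Thus elements of $\cR_k$ go to Laurent series in $x$ whose coefficients have
poles of order at most $k$ at $s=-\alpha$. The constant term of the image of
$Z_y$ is $\Ztop_y$. Finally, $y\mapsto\Ztop_y$ is constructible, and
$\Ztop_{\af,C}$ is its integral over $\pi^{-1}(C)$ with respect to the Euler
characteristic. So $\Ztop_{\af,C}$ has a pole of order at most $k$ at
$-\alpha$. All its poles are negative rational numbers, and the theorem
follows.
\end{proof}

\begin{ex}
Let $\af$ be generated by the $r\times r$ minors of a generic $d\times d$
matrix. By Docampo \cite[Thm.~6.5]{Doc} its topological zeta function is a
constant divided by
$$\prod_{i=0}^{r-1}\Big(s+\frac{(d-i)^2}{r-i}\Big).$$
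Hence this product divides $b_\af$. For $d=6$ and $r=4$ the number $-9$ is a
double pole, and so it is at least a double root.
\end{ex}

\begin{ex}
The following ideals are locally spherical, although their integral closure
need not be invariant. Let $X$ be smooth, affine and spherical, let
$\mathfrak b$ be a $G$-stable ideal, and let $g_1,\dots,g_l$ be general linear
combinations of a set of generators. Put $\af=\mathfrak b\cdot(g_1,\dots,g_l)$.

On the normalized blow-up of $\mathfrak b$ the $g_i$ are general members of a
base point free linear system. By Bertini's theorem their common zero set is
transversal to all orbits. \'Etale locally it is therefore the product of a
coordinate subspace of $\C^d$ with a fiber $S_0$ of $p$, and $S_0$ is spherical
for the identity component of the stabilizer of $o$ in $L$. Blowing up this
zero set gives the normalized blow-up of $\af$. It is \'etale locally the
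product of a toric variety with $S_0$, which is a model.
\end{ex}

\begin{rmk}
Let $X$ be affine, $\af=(f_1,\dots,f_r)$, and $g=\sum y_if_i$ on $X\times\C^r$.
Musta\c t\u a \cite{Mus} proved that $b_g=(s+1)b_\af$, and his formula for the
motivic zeta function gives $\Ztop_g=\Ztop_\af/(s+1)$ for the global zeta
functions. So \eqref{conj} holds for the global zeta function of the
hypersurface $g$ whenever $\af$ is locally spherical.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Br1} M. Brion, {\it Vers une g\'en\'eralisation des espaces
sym\'etriques}, J. Algebra {\bf 134} (1990), 115--143.

\bibitem{Br2} M. Brion, {\it Curves and divisors in spherical varieties}, in:
Algebraic groups and Lie groups, Cambridge Univ. Press, 1997, 21--34.

\bibitem{BLV} M. Brion, D. Luna and Th. Vust, {\it Espaces homog\`enes
sph\'eriques}, Invent. Math. {\bf 84} (1986), 617--632.

\bibitem{BMS} N. Budur, M. Musta\c t\u a and M. Saito, {\it Bernstein--Sato
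polynomials of arbitrary varieties}, Compos. Math. {\bf 142} (2006), 779--797.

\bibitem{BSZ} N. Budur, Q. Shi and H. Zuo, {\it The monodromy conjecture for
remarkable poles}, arXiv:2611.30999.

\bibitem{DY} D. Davis and R. Yang, {\it Multivariate V-filtrations and the
Strong Monodromy Conjecture for hyperplane arrangements}, arXiv:2605.25314.

\bibitem{DL1} J. Denef and F. Loeser, {\it Caract\'eristiques
d'Euler--Poincar\'e, fonctions z\^eta locales et modifications analytiques},
J. Amer. Math. Soc. {\bf 5} (1992), 705--720.

\bibitem{DL2} J. Denef and F. Loeser, {\it Motivic Igusa zeta functions},
J. Algebraic Geom. {\bf 7} (1998), 505--537.

\bibitem{Doc} R. Docampo, {\it Arcs on determinantal varieties}, Trans. Amer.
Math. Soc. {\bf 365} (2013), 2241--2269.

\bibitem{HMY} J. Howald, M. Musta\c t\u a and C. Yuen, {\it On Igusa zeta
functions of monomial ideals}, Proc. Amer. Math. Soc. {\bf 135} (2007),
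3425--3433.

\bibitem{KSZ} T. Kimura, F. Sato and X.-W. Zhu, {\it On the poles of $p$-adic
complex powers and the $b$-functions of prehomogeneous vector spaces}, Amer. J.
Math. {\bf 112} (1990), 423--437.

\bibitem{Kn1} F. Knop, {\it The Luna--Vust theory of spherical embeddings}, in:
Proceedings of the Hyderabad Conference on Algebraic Groups, Manoj Prakashan,
1991, 225--249.

\bibitem{Kn2} F. Knop, {\it The asymptotic behavior of invariant collective
motion}, Invent. Math. {\bf 116} (1994), 309--328.

\bibitem{Loe} F. Loeser, {\it Fonctions d'Igusa $p$-adiques et polyn\^omes de
Bernstein}, Amer. J. Math. {\bf 110} (1988), 1--21.

\bibitem{LS} F. Loeser and J. Sebag, {\it Motivic integration on smooth rigid
varieties and invariants of degenerations}, Duke Math. J. {\bf 119} (2003),
315--344.

\bibitem{LRWW} A. C. L\H orincz, C. Raicu, U. Walther and J. Weyman,
{\it Bernstein--Sato polynomials for maximal minors and sub-maximal Pfaffians},
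Adv. Math. {\bf 307} (2017), 224--252.

\bibitem{LY} A. C. L\H orincz and R. Yang, {\it Filtrations on D-modules and
multiplicities of roots of Bernstein--Sato polynomials}, arXiv:2609.05215.

\bibitem{LZ} R. Lyu and X. Zhang, {\it Remarks on the monodromy conjecture for
symmetric determinantal hypersurfaces}, arXiv:2610.18395.

\bibitem{Mal} B. Malgrange, {\it Int\'egrales asymptotiques et monodromie},
Ann. Sci. \'Ecole Norm. Sup. {\bf 7} (1974), 405--430.

\bibitem{MTV} A. Melle-Hern\'andez, T. Torrelli and W. Veys, {\it On `maximal'
poles of zeta functions, roots of $b$-functions and monodromy Jordan blocks},
J. Topol. {\bf 2} (2009), 517--526.

\bibitem{Mus} M. Musta\c t\u a, {\it Bernstein--Sato polynomials for general
ideals vs.\ principal ideals}, Proc. Amer. Math. Soc. {\bf 150} (2022),
3655--3662.

\bibitem{Tim} D. A. Timashev, {\it Homogeneous spaces and equivariant
embeddings}, Encyclopaedia Math. Sci. {\bf 138}, Springer, 2011.

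\end{thebibliography}

\end{document}
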